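# Optimality of the Metropolis-adjusted Langevin algorithm among exact Markov chain samplers with few queries per step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lower bound on the mixing time of every Markov chain that leaves smooth strongly log-concave distributions exactly invariant and uses $q$ evaluations of the potential and its gradient per step. In dimension $d$ and for condition number $\kappa$, a reversible chain needs $\kappa\sqrt d/q^5$ steps up to a logarithmic factor, even from a warm start. The Metropolis-adjusted Langevin algorithm is therefore minimax optimal among all reversible exact chains with polylogarithmically many queries per step. For nonreversible chains with auxiliary variables, the bound is $\sqrt\kappa\,d^{1/4}/q^{5/2}$. If the derivatives up to order $s$ are Lipschitz in the Frobenius norm, both bounds hold with $\sqrt d$ replaced by $d^{1/(s+1)}$. In particular, the classical exponent $1/3$ cannot be lowered for $s=2$.

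## 1 Introduction

We study how fast a Markov chain can mix if it must preserve exactly the distribution
$$\pi_V(dx)\propto e^{-V(x)}dx,\qquad x\in\mathbb R^d,$$
and can only evaluate $V$ and $\nabla V$. For $\kappa\ge2$ and an integer $s\ge1$, let $\mathcal V_s(d,\kappa)$ be the set of $V\in C^{s+1}(\mathbb R^d)$ such that, for all $x,y$,
$$\kappa^{-1}I\preceq\nabla^2V(x)\preceq I,\qquad \|\nabla^jV(x)-\nabla^jV(y)\|_F\le|x-y|\quad(2\le j\le s).\tag{1.1}$$
Here $\|\cdot\|_F$ is the Euclidean norm of the array of entries of a tensor. For $s=1$ the second condition is void, and we obtain the usual class of smooth strongly convex potentials. For $s=2$ it is the strong Hessian Lipschitz condition of [6]. For every $s$, it holds for product potentials $\sum_iv(x_i)$ with $|v^{(j+1)}|\le1$ for $2\le j\le s$.

An *update* is a randomized procedure that receives a point $X$, queries $(V,\nabla V)$ at $N$ adaptively chosen points, and returns a point $Y$. The queries, the decision to stop and the output are measurable functions of $X$, of an independent random seed and of the previous answers. The procedure may depend on $d,\kappa,s$, but it has no other information on $V$. We write $\mathbb P_V$ for its law when $X\sim\pi_V$.

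The update is *exact* for a class of potentials if $Y\sim\pi_V$ under $\mathbb P_V$ for every $V$ in the class. An update for $\mathcal V_s(d,\kappa)$ has *cost* $q$ if $\mathbb P_V(N>q)\le(\kappa d)^{-2}$ for all $V$ in this class. Metropolis–Hastings steps with any proposal computed from the queries are exact. So are multiple-try and delayed rejection steps, and adjusted Hamiltonian Monte Carlo.

We also allow *lifted* chains. These have a state $(x,v)$ and an invariant law $\pi_V(dx)Q(x,dv)$, where the kernel $Q$ does not depend on $V$, as for a Gaussian momentum. Drawing $v\sim Q(X,\cdot)$ and making one step is then an exact update, and the cost of the chain is the cost of this update.

**Metropolis-adjusted Langevin algorithm.** The standard exact method, MALA, proposes
$$X-h\nabla V(X)+\sqrt{2h}\,g,\qquad g\sim\mathcal N(0,I),$$
and applies the Metropolis rule. It has cost $2$. On smooth product targets it needs of order $d^{1/3}$ steps [15], while Hamiltonian Monte Carlo needs of order $d^{1/4}$ gradient evaluations [2]. On $\mathcal V_1(d,\kappa)$ the exponent of MALA is $1/2$ [10].

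More precisely, call an initial law *$2$-warm* if its density with respect to the invariant law is at most $2$. By [19, Theorem 1], lazy MALA with a step size depending only on $d$ and $\kappa$ reaches total variation distance $1/4$ from any $2$-warm start within
$$C\kappa\sqrt d\,\log^3(\kappa d)\tag{1.2}$$
steps. For $\kappa$ polynomial in $d$, no step size does better, up to logarithms [19, Theorem 2].

This optimality statement compares MALA only with itself. The lower bounds of [10, 11, 19] rest on the explicit acceptance probability of MALA or of the leapfrog scheme. Lee, Shen and Tian [11] point out that such bounds are specific to the algorithm, and put forward algorithm-independent bounds as the goal. Other results use the rejection probability of a given chain [4], or structural assumptions on a piecewise deterministic process [8]. It has remained open whether a different proposal, or a different way of enforcing invariance, can improve (1.2) at a comparable cost per step.

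Query lower bounds for arbitrary samplers, such as [9], do not decide this question. In fact, for $\kappa=2$ and a known minimizer, $C_\varepsilon d^\varepsilon$ queries give an approximate sample for every $\varepsilon>0$ [14]. A polynomial dependence on $d$ must therefore come from the structure of the chain.

**New lower bounds.** We show that exact invariance is enough. Let $\kappa$ be polynomial in $d$ and let $q\le d^{1/5}$. For every exact chain of cost $q$, we find a target in $\mathcal V_s(d,\kappa)$ and a $2$-warm start for which the mixing time is at least
$$\frac{c\,\kappa\,d^{1/(s+1)}}{q^5(\log d)^{3/2}}\quad\text{(reversible chains)},\qquad 
\frac{c\,\sqrt\kappa\,d^{1/(2s+2)}}{q^{5/2}(\log d)^{3/4}}\quad\text{(all chains, possibly lifted)}.\tag{1.3}$$

For $s=1$ and polylogarithmic $q$, the first bound matches (1.2) jointly in $\kappa$ and $d$. This settles the question for reversible chains. For $s=2$, it shows that no such chain improves, uniformly over the class, on the exponent $1/3$ of [15].

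For $s=1$, the second bound has the order $\sqrt\kappa\,d^{1/4}$ of the accelerated warm-start sampler of [7]. We do not claim that this sampler is exact in our sense. Nor do we claim that the powers of $q$, or the bounds for $s\ge2$, are attained.

The proof has two parts. First, if an update makes a long move with few queries, the potential can be raised around the endpoint by a staircase that is flat at all queried points. The gradients do not change, as in the resisting oracle arguments of [13]. The values do change, but a random background masks this change, and exactness is contradicted. Second, we compose the potential with a random matrix whose kernel cannot be located with few queries.

**Outline and main results.** Section 2 bounds the displacement of an exact update for well-conditioned potentials (Theorem 2.4). In Section 3 we introduce the condition number, prove the main estimate (Theorem 3.3) and deduce (1.3) (Corollary 3.4). The Appendix contains the derivative estimates for the random background. Standard facts on Gaussian vectors, matrices and fields are taken from [1, 18].

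## 2 Displacement of an exact update: analysis in the well-conditioned case

For $U\in C^{s+1}(\mathbb R^d)$ set
$$[U]=\max_{1\le j\le s}\ \sup_{x\in\mathbb R^d,\ |u|=1}\|\partial_u\nabla^jU(x)\|_F,\qquad 
\mathcal W_s(d)=\Big\{\tfrac12|x|^2+U:\ [U]\le\tfrac12\Big\}.$$
The term $j=1$ is the operator norm of the Hessian. Hence $\frac12I\preceq\nabla^2W\preceq\frac32I$ for $W\in\mathcal W_s(d)$.

Fix $K\ge1$. In this section $C$ denotes constants that depend only on $s$, and $d$ is large in terms of $s$ and $K$. We use the parameters
$$A=3(K+3)\log d,\qquad\lambda^2=8C_0A,\qquad w=C_1d^{\frac{s}{2s+2}}(\log d)^{3/4},\qquad R=\frac{\sqrt d}{w}.\tag{2.1}$$
The constant $C_0=C_0(s)$ comes from Lemma 2.2, and $C_1=C_1(s,K)\ge1$ is chosen below. Note that $w\ge d^{1/4}$ and $1\le R\le d^{1/4}$.

### 2.1 Construction of the random potential

Put $k=2s+8$, $m_1=s+6$ and $m_2=2s+7$. Then $2m_1-k=4$ and $2m_2-k=k-2$. Define
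$$\sigma(\xi)=\big(R^{-2m_1}+|\xi|^{2m_1}+|\xi|^{2m_2}\big)^{-1},\qquad\xi\in\mathbb R^k.$$
In polar coordinates, the moments $M_i=\int|\xi|^{2i}\sigma(\xi)\,d\xi$ are seen to satisfy
$$M_0\le CR^4,\qquad M_1\le CR^2,\qquad M_i\le C\log d\quad(2\le i\le s+2).\tag{2.2}$$

Let $\Gamma$ be a $k\times d$ matrix with independent standard Gaussian entries. Let $\Phi$ be the centered stationary Gaussian field on $\mathbb R^d$ with covariance
$$\mathbb E\,\Phi(y)\Phi(y')=\mathbb E_\Gamma\int e^{i\langle\xi,\Gamma(y-y')\rangle}\sigma(\xi)\,d\xi .\tag{2.3}$$
Its spectral measure is the mixture of the laws $\mathcal N(0,|\xi|^2I_d)$ with weight $\sigma(\xi)d\xi$. Since $M_{s+2}<\infty$, we may take $\Phi$ with $C^{s+1}$ paths. The spectral measure has a positive density, so the values and gradients of $\Phi$ at finitely many distinct points form a nondegenerate Gaussian vector. The background field is
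$$F(x)=\lambda\Phi(x/w).$$

To localize it, let $\chi(x)=\chi_0(|x|^2/d)$, where $\chi_0$ is smooth with values in $[0,1]$, equal to $1$ on $[0,9]$ and to $0$ on $[16,\infty)$. Set
$$\|U\|_*=\sup_{|x|\le4\sqrt d}\ \max\Big\{\frac{|U(x)|}{d},\ \frac{|\nabla U(x)|}{\sqrt d},\ \max_{1\le j\le s}\sup_{|u|=1}\|\partial_u\nabla^jU(x)\|_F\Big\}.$$
The following lemma is proved in the Appendix.

**Lemma 2.1.**

(i) There is $C_*=C_*(s)\ge1$ such that $[\chi U]\le C_*\|U\|_*$ for all $U\in C^{s+1}(\mathbb R^d)$.

(ii) With probability at least $1-e^{-4d}$, we have $\|F\|_*\le C\lambda R^sw^{-1}\log d$.

By (2.1), $R^s/w\le C_1^{-2}(\log d)^{-3/2}$, and $\lambda/\sqrt{\log d}$ is a constant. We choose $C_1$ so that the bound in (ii) is at most $\delta=1/(4C_*)$. Define
$$\mathcal G=\{\|F\|_*\le\delta\},\qquad W_F=\tfrac12|x|^2+\chi F,\qquad Z(F)=\int e^{-W_F}dx,\qquad Z_0=\mathbb E[1_{\mathcal G}Z(F)].$$
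On $\mathcal G$ we have $W_F\in\mathcal W_s(d)$. Let $\nu$ be the law of $W_F$ under the probability measure with density $1_{\mathcal G}Z(F)/Z_0$. This law does not depend on any algorithm.

We record two tail bounds. On $\mathcal G$ we have $|\chi F|\le d/4$, so comparison with the standard Gaussian gives
$$\pi_{W_F}(|x|>3\sqrt d)\le e^{d/2}e^{-2d}\le e^{-d}.\tag{2.4}$$
Likewise $Z_0\ge\frac12(2\pi)^{d/2}e^{-d/4}$. Moreover $\operatorname{Var}F(x)\le C\lambda^2R^4\le d/4$, so the Cauchy–Schwarz inequality gives $\mathbb E[1_{\mathcal G^c}e^{-F(x)}]\le e^{-2d+d/4}$. Therefore
$$\mathbb E\Big[1_{\mathcal G^c}\int e^{-|x|^2/2-F(x)}dx\Big]\le e^{-d}Z_0.\tag{2.5}$$

### 2.2 Staircase perturbations

We first estimate how visible a change of the values is when the gradients stay fixed. The proof combines Shepard's interpolation formula [16] with a Fourier argument of the kind used for radial kernels [12].

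**Lemma 2.2.** Let $x_1,\dots,x_n\in\mathbb R^d$ be distinct, and let $\Sigma$ be the covariance matrix of $(F(x_j),\nabla F(x_j))_{j\le n}$. Let $e\in\mathbb R^n$ be such that $|x_i-x_j|\ge w$ whenever $e_i\ne e_j$, and put $\bar e=(e_j,0)_{j\le n}$. Then, with $C_0$ depending only on $s$,
$$\bar e^{\,T}\Sigma^{-1}\bar e\le\frac{C_0}{\lambda^2}\Big(\sum_{i<j}\frac{w^4(e_i-e_j)^2}{|x_i-x_j|^4}+R^{-4}\sum_je_j^2\Big).\tag{2.6}$$

*Proof. Interpolation in $\mathbb R^k$.* Let $z_1,\dots,z_n\in\mathbb R^k$ be distinct. Put $d_j(z)=|z-z_j|$ for $j\ge1$, and add an index $0$ with $d_0=R$ and $e_0=0$. Define
$$\omega_j=\frac{d_j^{-2m_2}}{\sum_{i=0}^nd_i^{-2m_2}},\qquad g=\sum_{j=0}^ne_j\omega_j .$$
The rational function $g$ is smooth on $\mathbb R^k$, with $g(z_j)=e_j$ and $\nabla g(z_j)=0$.

Let $D_i$ be the set where $d_i=\min_{0\le j\le n}d_j$. On $D_i$, the derivatives of order $m$ of $d_j^{-2m_2}$ are bounded by $Cd_j^{-2m_2}d_i^{-m}$. The quotient rule then gives $|\nabla^m\omega_j|\le C\omega_jd_i^{-m}$, with $C$ independent of $n$. We also have $\sum_j\omega_j=1$ and $\omega_j\le(d_i/d_j)^{2m_2}$. For $m\in\{m_1,m_2\}$, Jensen's inequality thus yields
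$$|\nabla^mg|^2\le Cd_i^{-2m}\sum_j\omega_j(e_j-e_i)^2\le C\sum_{j\ne i}(e_j-e_i)^2d_j^{-2m}\qquad\text{on }D_i.$$

If $i,j\ge1$, then $d_j\ge|z_i-z_j|/2$ on $D_i$. Since $2m>k$, we get $\int_{D_i}d_j^{-2m}\le C|z_i-z_j|^{k-2m}$. On $D_0$ we have $d_j\ge R$, and for $i\ge1$ the set $D_i$ lies in a ball of radius $R$. Hence $\int_{D_i}d_j^{-2m}\le CR^{k-2m}$ when $i=0$ or $j=0$.

Finally, $g^2\le\sum_je_j^2\omega_j$ and $\omega_j\le\min\{1,(R/d_j)^{2m_2}\}$, so $\int g^2\le CR^k\sum_je_j^2$. By Plancherel's identity,
$$\int\frac{|\hat g|^2}{\sigma}\le C\sum_{i<j}(e_i-e_j)^2\big(|z_i-z_j|^{-4}+|z_i-z_j|^{-(k-2)}\big)+CR^{-4}\sum_je_j^2.\tag{2.7}$$

*Projection.* Put $y_j=x_j/w$, and consider a linear form
$$\mu(U)=\sum_j\big(\alpha_jU(y_j)+\langle v_j,\nabla U(y_j)\rangle\big).$$
The left side of (2.6) is the supremum, over all $\mu\neq0$, of $(\sum_j\alpha_je_j)^2/(\lambda^2\operatorname{Var}\mu(\Phi))$.

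The points $z_j=\Gamma y_j$ are almost surely distinct. Let $g_\Gamma$ be the interpolant above, so that $\sum_j\alpha_je_j=\mu(g_\Gamma\circ\Gamma)$. Fourier inversion applies to $g_\Gamma$ and its gradient, because $m_2>k/2+1$. The Cauchy–Schwarz inequality in $(\xi,\Gamma)$ and (2.3) then give
$$\Big(\sum_j\alpha_je_j\Big)^2\le C\,\mathbb E_\Gamma\!\int\frac{|\hat g_\Gamma|^2}{\sigma}\ \cdot\ \mathbb E_\Gamma\!\int\big|\mu(e^{i\langle\xi,\Gamma\,\cdot\rangle})\big|^2\sigma(\xi)\,d\xi
=C\operatorname{Var}\mu(\Phi)\ \mathbb E_\Gamma\!\int\frac{|\hat g_\Gamma|^2}{\sigma}.$$
For $b\in\{4,k-2\}$ we have $\mathbb E|\Gamma y|^{-b}\le C|y|^{-b}$, since $b<k$. Only pairs with $|y_i-y_j|\ge1$ contribute to (2.7). Taking the expectation of (2.7) proves (2.6). ∎

Let $1\le n\le R$, and let $T\subset\{3,\dots,49n\}$ have $n$ elements. Fix a smooth function $\psi$ with values in $[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. The staircase centered at $z\in\mathbb R^d$ is
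$$f_{z,T}(x)=A\sum_{\tau\in T}\psi\Big(\frac{|x-z|}{w}-\tau\Big).$$
It equals $nA$ on the ball $|x-z|\le2w$.

At any point, at most three terms of this sum are not locally constant. For $|y|\ge2$, the $j$-th derivative of $\psi(|y|-\tau)$ is a sum of boundedly many permutations of tensors $c(|y|)(y/|y|)^{\otimes(j-2l)}\otimes I^{\otimes l}$, with $c$ and $c'$ bounded. Hence
$$\|\partial_u\nabla^jf_{z,T}\|_F\le CAw^{-j-1}d^{j/4}\le CA/w.$$
Also $|f_{z,T}|\le RA$ and $|\nabla f_{z,T}|\le CA/w$. Thus $\|f_{z,T}\|_*\le\delta$ for large $d$, and Lemma 2.1(i) gives
$$\tfrac12|x|^2+\chi(F+f_{z,T})\in\mathcal W_s(d)\qquad\text{on }\mathcal G,\text{ for all }z,T.\tag{2.8}$$

Now let $x_1,\dots,x_n$ be distinct points, one of which is denoted by $Y$. Put
$$r_j=\frac{|x_j-Y|}{w},\qquad\Lambda(\tau)=\sum_{j=1}^n(1+|\tau-r_j|)^{-3/2}.$$
We call $T$ *admissible* if $\Lambda(\tau)\le1/8$ for all $\tau\in T$. Its *profile* is the vector $e$ with $e_j=A\,\#\{\tau\in T:\tau>r_j\}$.

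**Lemma 2.3.** An admissible set $T$ exists. For every admissible $T$ with profile $e$, the following hold.

(i) If $|z-Y|\le w$, then $f_{z,T}=e_j$ in a neighborhood of $x_j$, for every $j$.

(ii) $\bar e^{\,T}\Sigma^{-1}\bar e\le nA/4$.

*Proof.* We have $\sum_{\tau\in\mathbb Z}\Lambda(\tau)\le2n\sum_{m\ge1}m^{-3/2}<6n$. So fewer than $48n$ integers have $\Lambda(\tau)>1/8$, and at least $n$ elements of $\{1,\dots,49n\}$ have $\Lambda(\tau)\le1/8$. Each of these satisfies $|\tau-r_j|\ge3$ for all $j$. Since one $r_j$ vanishes, they are at least $3$. This proves existence.

If $|z-Y|\le w$, then $|x_j-z|/w$ differs from $r_j$ by at most $1$. It is therefore at distance at least $2$ from every $\tau\in T$, on the same side as $r_j$. This gives (i).

For (ii), consider a pair with $r_i<r_j$. Put $D=r_j-r_i$, and let $m$ be the number of $\tau\in T$ between $r_i$ and $r_j$. Then $e_i-e_j=Am$ and $|x_i-x_j|\ge Dw$. If $m\ge1$, then $D\ge6$ and $m\le D$, and each of these $\tau$ satisfies $D\ge1+|\tau-r_i|$ and $D\ge1+|\tau-r_j|$. Therefore
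$$\frac{w^4(e_i-e_j)^2}{|x_i-x_j|^4}\le\frac{A^2m}{D^3}\le A^2\sum_{\tau\in T}(1+|\tau-r_i|)^{-3/2}(1+|\tau-r_j|)^{-3/2}.$$
The sum over all pairs is at most $A^2\sum_{\tau\in T}\Lambda(\tau)^2\le A^2n$. Also $R^{-4}\sum_je_j^2\le A^2n^3R^{-4}\le A^2n$. Lemma 2.2 now gives the bound $2C_0A^2n/\lambda^2=nA/4$. ∎

### 2.3 The displacement bound

**Theorem 2.4.** Let $s,K\ge1$ and let $d$ be large enough. For every update that is exact for $\mathcal W_s(d)$ and every integer $q\ge1$,
$$\int\mathbb P_W\big(N\le q,\ |Y-X|>156\,qw\big)\,\nu(dW)\le d^{-K}.$$

*Proof.* Put $n=q+2$, so that $52n\le156q$. By (2.4) and exactness, $|X|,|Y|\le3\sqrt d$ outside an event of probability $2e^{-d}$. It remains to bound the probability of
$$B=\{N\le q,\ \ |X|,|Y|\le3\sqrt d,\ \ |Y-X|>52nw\}.$$
This event is empty if $n>R$, so we assume $n\le R$.

*Step 1: densities of the answers.* For a potential $\frac12|x|^2+\chi U$, we may query $(U,\nabla U)$ and compute from it the answer that the update expects.

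Fix the starting point and the seed. We query the starting point, then the first $q$ points requested by the update, and then its output if it has stopped. Whenever a point is repeated, we reuse the stored answer. Whenever a point is repeated or none is specified, we query instead the first unused point of a fixed infinite sequence of distinct points.

This produces $n$ distinct points $x_1=X,x_2,\dots,x_n$ and answers $a=(a_1,\dots,a_n)\in(\mathbb R^{1+d})^n$. The point $x_j$ is a function of $a_1,\dots,a_{j-1}$. On $\{N\le q\}$, the output $Y$ is one of the $x_j$.

For a deterministic $e\in\mathbb R^n$, define the *$e$-shifted run* by answering the $j$-th query with $(F(x_j)+e_j,\nabla F(x_j))$. Given the previous answers, the point $x_j$ is fixed, and the next answer has the usual Gaussian conditional law. Multiplying these conditional densities shows that $a$ has the probability density
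$$\rho_e(a)=\det(2\pi\Sigma(a))^{-1/2}\exp\big(-\tfrac12(a-\bar e)^T\Sigma(a)^{-1}(a-\bar e)\big),$$
where $\Sigma(a)$ is the covariance matrix at the points $x_j(a)$. In particular,
$$\rho_0(a)^2=\rho_e(a)\,\rho_{-e}(a)\exp\big(\bar e^{\,T}\Sigma(a)^{-1}\bar e\big).\tag{2.9}$$

Let $a_1^0$ be the value component of $a_1$. On triples $(x,\text{seed},a)$ with $|x|\le3\sqrt d$, define the measure
$$\mathcal M_e=e^{-|x|^2/2-a_1^0}\,\rho_e(a)\,dx\,\mathbb P(d\,\text{seed})\,da .$$
The definition of $\nu$ gives $\int\mathbb P_W(B)\,\nu(dW)\le\mathcal M_0(B)/Z_0$. If $e_1=0$, then $a_1^0=F(x)$ in the shifted run, so (2.5) shows that $\mathcal M_e$ has total mass at most $2Z_0$.

*Step 2: change of measure.* Let $B_{T,e}$ be the part of $B$ on which $T$ is admissible with profile $e$. By Lemma 2.3, these events cover $B$. At most $2^{49n}(n+1)^n$ of them are nonempty. Each nonempty one has $e_1=0$, since $r_1>52n$.

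By (2.9), Lemma 2.3(ii) and the Cauchy–Schwarz inequality,
$$\mathcal M_0(B_{T,e})^2\le e^{nA/4}\,\mathcal M_e(B_{T,e})\,\mathcal M_{-e}(B_{T,e})\le2Z_0\,e^{nA/4}\,\mathcal M_e(B_{T,e}).\tag{2.10}$$

*Step 3: use of exactness.* We claim that
$$\mathcal M_e(B_{T,e})\le2e^{-nA}Z_0.\tag{2.11}$$
The left side is the integral of $e^{-|x|^2/2-F(x)}$ over those $F$, $x$ and seeds whose $e$-shifted run lies in $B_{T,e}$. By (2.5), the event $\mathcal G^c$ contributes at most $e^{-d}Z_0\le e^{-nA}Z_0$.

Fix a realization of $F$ in $\mathcal G$, and put $W_z=W_F+\chi f_{z,T}$. Let $Y_z$ be the output of the update for $W_z$, with the same starting point and seed.

Suppose that the shifted run lies in $B_{T,e}$ and has output $Y$. If $|z-Y|\le w$, then Lemma 2.3(i) and induction on $j$ show that the run with $U=F+f_{z,T}$ coincides with the shifted run. Hence $Y_z=Y$ and $W_z(x)=\frac12|x|^2+F(x)$.

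Let $\varphi$ be the uniform probability density on the ball of radius $w$ centered at the origin. We have shown that
$$1_{B_{T,e}}\,e^{-|x|^2/2-F(x)}\le\int\varphi(Y_z-z)\,1_{\{|Y_z|\le3\sqrt d\}}\,e^{-W_z(x)}\,dz .$$
Integrate over $x$ and the seed. By (2.8), the update preserves the measure $e^{-W_z}dx$ for each $z$. The integral is therefore at most
$$\iint\varphi(y-z)\,1_{\{|y|\le3\sqrt d\}}\,e^{-W_z(y)}\,dy\,dz\le e^{-nA}Z(F),$$
because $W_z(y)=W_F(y)+nA$ wherever the integrand is nonzero. Taking the expectation over $\mathcal G$ proves (2.11).

*Step 4: conclusion.* From (2.10) and (2.11), $\mathcal M_0(B_{T,e})\le2e^{-3nA/8}Z_0$. Summing over $(T,e)$ gives, for large $d$,
$$\frac{\mathcal M_0(B)}{Z_0}\le2\big(2^{49}(n+1)e^{-3A/8}\big)^n\le2d^{-K-1}.$$
Adding the probability $2e^{-d}$ excluded at the start proves the theorem. ∎

## 3 Analysis in the ill-conditioned case

Let $1\le q\le d^{1/5}$ be an integer, and put
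$$t=q+1,\qquad p=d-\Big\lceil\frac{d}{80t}\Big\rceil .$$
Let $G$ be a $p\times d$ matrix with independent $\mathcal N(0,1/d)$ entries. It satisfies $\|G\|\le3$ with probability at least $1-e^{-d/2}$.

### 3.1 Setting: a regression model

For $W\in\mathcal W_s(p)$ and $b\in\mathbb R^p$, consider the potential
$$V(x)=W\big(\tfrac16Gx-b\big)+\frac{|x|^2}{2\kappa}.\tag{3.1}$$
If $\|G\|\le3$, then $\kappa^{-1}I\preceq\nabla^2V\preceq(\frac38+\kappa^{-1})I\preceq I$. Composition with a contraction does not increase the Frobenius Lipschitz constants in (1.1). Hence $V\in\mathcal V_s(d,\kappa)$.

The distribution $\pi_V$ is a posterior law. Given $G$ and $W$, draw independently
$$X\sim\mathcal N(0,\kappa I_d),\qquad\zeta\sim\pi_W,\qquad\text{and set}\quad b=\tfrac16GX-\zeta.\tag{3.2}$$
The pair $(b,X)$ has density proportional to $e^{-V(X)}$. Thus $X$ has law $\pi_V$ conditionally on $(G,W,b)$.

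**Proposition 3.1.** Fix an exact update for $\mathcal V_s(d,\kappa)$ and a matrix $G$ with $\|G\|\le3$. Given $\zeta\in\mathbb R^p$, draw $X$ and define $b$ as in (3.2). Run the update on (3.1) from $X$, and return
$$\zeta'=\zeta+\tfrac16G(Y-X).$$
This procedure is an exact update for $\mathcal W_s(p)$, with the same number of queries.

*Proof.* Since $G$ and $b$ are known to the procedure, each query to $V$ requires one query to $W$. If $\zeta\sim\pi_W$, both $X$ and $Y$ have law $\pi_V$ conditionally on $b$. So $(b,Y)$ and $(b,X)$ have the same law. It follows that $\zeta'=\frac16GY-b$ has the law of $\frac16GX-b=\zeta$. ∎

Theorem 2.4 therefore controls $G(Y-X)$. It remains to exclude large moves close to the kernel of $G$.

### 3.2 Adaptive matrix–vector products

The next lemma uses the Gaussian conditioning argument of [3, 17]. After adaptive products $Gu_i$ and $G^Tv_j$, the compression of $G$ to the orthogonal complements of the $u_i$ and of the $v_j$ still has independent $\mathcal N(0,1/d)$ entries, conditionally on the answers.

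**Lemma 3.2.** Let $d$ be large. Suppose that a procedure performs $q$ rounds, each consisting of one product with $G$ followed by one product with $G^T$, and then outputs $\Delta\in\mathbb R^d$. Then
$$\mathbb P\big(|\Delta|>2t\,|G\Delta|\big)\le5\exp(-d^{2/5}/2).$$

*Proof.* Add a last round in which $G\Delta$ is computed. By orthogonalization, we may assume that the queries, in order, are $u_1,v_1,\dots,u_t,v_t$, that the $u_i$ and the $v_i$ form orthonormal families, and that $\Delta=\sum_i\alpha_iu_i$.

Let $g_i$ be the component of $Gu_i$ orthogonal to $v_1,\dots,v_{i-1}$. Let $h_i$ be the component of $G^Tv_i$ orthogonal to $u_1,\dots,u_i$. For $j<i$ we have $\langle v_j,Gu_i\rangle=\langle h_j,u_i\rangle$, while $\langle h_j,u_i\rangle=0$ for $j\ge i$. Thus
$$G\Delta=\sum_i\alpha_ig_i+\sum_j\langle h_j,\Delta\rangle v_j.\tag{3.3}$$

Conditionally on the past, $g_i$ and $h_i$ are centered Gaussian vectors on the indicated orthogonal complements, with covariance $I/d$. Add independent $\mathcal N(0,1/d)$ components in the missing directions. This turns $(g_i)$ and $(h_i)$ into families of independent $\mathcal N(0,I_p/d)$ and $\mathcal N(0,I_d/d)$ vectors. At most $t^2$ scalar variables are added to each family.

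We use two Gaussian bounds, each failing with probability at most $\exp(-d^{2/5}/2)$ per inequality. The added part of each family has Frobenius norm at most $(t+d^{1/5})/\sqrt d$. The singular values of an $m\times t$ matrix with independent $\mathcal N(0,1/d)$ entries lie within $(\sqrt t+d^{1/5})/\sqrt d$ of $\sqrt{m/d}$.

Put $\varepsilon=1/(20t)$. These errors are $O(d^{-3/10})=o(\varepsilon)$, and $1-\sqrt{p/d}\le\varepsilon/4+1/d$. So, with the stated probability, the singular values of $[g_1,\dots,g_t]$ lie in $[1-\varepsilon,1+\varepsilon]$, and $\|[h_1,\dots,h_t]\|\le1+\varepsilon$. We work on this event and normalize $|\Delta|=1$.

For $0\le l\le t$, set
$$\beta_l=\Big(\sum_{i>l}\alpha_i^2\Big)^{1/2},\qquad P_l=\sum_{i>l}\alpha_ig_i.$$
Then $P_l$ is orthogonal to $v_1,\dots,v_l$. It satisfies $|P_l|\le(1+\varepsilon)\beta_l$ and $\langle P_0,P_l\rangle\ge\beta_l^2-3\varepsilon\beta_l$.

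For $j>l$, the vector $h_j$ is orthogonal to $u_1,\dots,u_{l+1}$. Hence $\sum_{j>l}\langle h_j,\Delta\rangle^2\le(1+\varepsilon)^2\beta_{l+1}^2$. Taking the scalar product of (3.3) with $P_l$ gives, for $l<t$,
$$(1+\varepsilon)\beta_l|G\Delta|\ge\beta_l^2-3\varepsilon\beta_l-(1+\varepsilon)^2\beta_l\beta_{l+1}.$$
Consequently
$$\beta_l-\beta_{l+1}\le(1+\varepsilon)|G\Delta|+6\varepsilon,$$
which also holds when $\beta_l=0$. Sum over $l=0,\dots,t-1$, using $\beta_0=1$ and $\beta_t=0$. We obtain $1\le1.05\,t|G\Delta|+0.3$, so $|G\Delta|\ge1/(2t)$. ∎

### 3.3 Main estimate and mixing times

Combining the two parts, we find a direction in which the target is wide and the update moves little.

**Theorem 3.3.** Let $s\ge1$ and $\gamma>0$. There are $C$ and $d_0$, depending only on $s$ and $\gamma$, with the following property. Let $d\ge d_0$, $2\le\kappa\le d^\gamma$ and $1\le q\le d^{1/5}$. For every exact update of cost $q$ for $\mathcal V_s(d,\kappa)$, there exist $V\in\mathcal V_s(d,\kappa)$ and a unit vector $\theta$ such that, under $\mathbb P_V$,
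$$\langle\theta,X\rangle\sim\mathcal N(0,\kappa),\qquad
\mathbb E_V\langle\theta,Y-X\rangle^2\le\eta:=\frac{C\,q^5(\log d)^{3/2}}{d^{1/(s+1)}}.$$

*Proof.* Use Theorem 2.4 in dimension $p\in[d/2,d]$, with $K=2\gamma+3$. The corresponding width satisfies $w^2\le Cd^{s/(s+1)}(\log d)^{3/2}$. Draw $W\sim\nu$ independently of $G$, draw $(X,\zeta,b)$ as in (3.2), and run the update on (3.1).

Applying Proposition 3.1 and Theorem 2.4 for each fixed $G$ gives
$$\mathbb P\big(\|G\|\le3,\ N\le q,\ |G(Y-X)|>936\,qw\big)\le p^{-K}.\tag{3.4}$$

Next condition on $W,\zeta,X$ and the seed, which are jointly independent of $G$. A query at $x$ is answered as follows. One computes $y=\zeta+\frac16G(x-X)$ and returns
$$V(x)=W(y)+\frac{|x|^2}{2\kappa},\qquad\nabla V(x)=\tfrac16G^T\nabla W(y)+\frac x\kappa.$$
This is one round in the sense of Lemma 3.2. Stop the update after $q$ queries. Put $\Delta=Y-X$ if it has finished, and $\Delta=0$ otherwise. Lemma 3.2 and (3.4) yield
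$$\mathbb P\big(\|G\|\le3,\ N\le q,\ |Y-X|>1872\,tqw\big)\le p^{-K}+5e^{-d^{2/5}/2}\le\tfrac12(\kappa d)^{-2}.$$

We have $\mathbb P(\|G\|\le3)\ge1/2$, and $X\sim\pi_V$ conditionally on $(G,W,b)$. Hence some fixed triple $(G,W,b)$ with $\|G\|\le3$ defines a potential $V\in\mathcal V_s(d,\kappa)$ such that
$$\mathbb P_V\big(N\le q,\ |Y-X|>1872\,tqw\big)\le(\kappa d)^{-2}.$$
Since the update has cost $q$, the event $\Omega=\{|Y-X|\le1872\,tqw\}$ satisfies $\mathbb P_V(\Omega^c)\le2(\kappa d)^{-2}$.

The kernel of $G$ has dimension at least $d/(160q)$. Averaging over an orthonormal basis of this kernel, we find a unit vector $\theta\in\ker G$ with
$$\mathbb E_V\big[1_\Omega\langle\theta,Y-X\rangle^2\big]\le Cq^5w^2/d.$$
By (3.1) and exactness, both $\langle\theta,X\rangle$ and $\langle\theta,Y\rangle$ have law $\mathcal N(0,\kappa)$. Thus $\mathbb E_V\langle\theta,Y-X\rangle^4\le48\kappa^2$. By the Cauchy–Schwarz inequality, $\Omega^c$ contributes at most $10/d$ to the second moment. Inserting the bound on $w^2$ completes the proof. ∎

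The passage to mixing times follows the usual distinction between diffusive motion for reversible chains and ballistic motion for lifted ones [5].

**Corollary 3.4.** Under the assumptions of Theorem 3.3, consider an exact chain of cost $q$, possibly lifted, with positions $(X_n)$. There exist $V\in\mathcal V_s(d,\kappa)$ and a $2$-warm start such that the law of $X_n$ is at total variation distance greater than $1/4$ from $\pi_V$ in each of the following cases:

(i) $n\le\sqrt{\kappa/(2000\eta)}$;

(ii) the chain is reversible and $n\le\kappa/(2000\eta)$.

For a reversible chain, the spectral gap on this target is at most $\eta/(2\kappa)$.

*Proof.* Take $V$ and $\theta$ from Theorem 3.3. For the stationary chain put $S_n=\langle\theta,X_n\rangle$. The triangle inequality in $L^2$ gives $\mathbb E(S_n-S_0)^2\le n^2\eta$.

If the transition operator $P$ is reversible, let $\phi=\langle\theta,x\rangle$. The spectral theorem and the inequality $1-r^n\le n(1-r)$ on $[-1,1]$ give
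$$\mathbb E(S_n-S_0)^2=2\langle\phi,(I-P^n)\phi\rangle\le2n\langle\phi,(I-P)\phi\rangle\le n\eta.$$
The same test function, whose variance is $\kappa$, gives the bound on the spectral gap.

In both cases (i) and (ii), we have $\mathbb E(S_n-S_0)^2\le\kappa/2000$. Start the chain from its invariant law conditioned on $S_0>0$. This start is $2$-warm, and
$$\mathbb P(S_n\le0\mid S_0>0)\le2\,\mathbb P\Big(0<S_0\le\tfrac{\sqrt\kappa}{10}\Big)+2\,\mathbb P\Big(|S_n-S_0|>\tfrac{\sqrt\kappa}{10}\Big)\le0.08+0.1.$$
The half-space $\{\langle\theta,x\rangle\le0\}$ has $\pi_V$-measure $1/2$, so the distance is at least $0.32$. ∎

This proves (1.3). Together with (1.2), it identifies the optimal mixing time. For $2\le\kappa\le d^\gamma$ and $2\le q\le(\log d)^{O(1)}$, the best worst-case mixing time on $\mathcal V_1(d,\kappa)$ from a $2$-warm start, over all reversible exact chains of cost $q$, is $\kappa\sqrt d$ up to logarithmic factors.

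**Remark 3.5.** As in the minimax formulation of [19], the algorithm is fixed before the target. Theorem 3.3 does not cover a chain that is given the minimizer or a preconditioner for $V$ in advance, nor one that stores target-dependent information from an adaptation phase. Such data can reveal directions in $\ker G$, and so can a Hessian oracle.

## Appendix

*Proof of Lemma 2.1.*

(i) The tensor $\nabla^a\chi$ is a sum of boundedly many permutations of terms
$$c\,\chi_0^{(a-l)}(|x|^2/d)\,(x/d)^{\otimes(a-2l)}\otimes(I/d)^{\otimes l}.$$
On $|x|\le4\sqrt d$, both $x/d$ and $I/d$ have Frobenius norm $O(d^{-1/2})$. Applying $\partial_u$ to such a term gains a further factor $O(d^{-1/2})$. Hence
$$|\partial_u\chi|\le Cd^{-1/2},\qquad\|\nabla^a\chi\|_F\le Cd^{-1/2},\qquad\|\partial_u\nabla^a\chi\|_F\le Cd^{-1}\qquad(1\le a\le s).$$
On the same ball,
$$|U|\le d\|U\|_*,\qquad\|\nabla^bU\|_F\le\sqrt d\,\|U\|_*\quad(1\le b\le s).$$
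For $b\ge2$, the last bound follows by summing the squared norms of the $d$ partial derivatives of $\nabla^{b-1}U$.

By Leibniz's rule, $\partial_u\nabla^j(\chi U)$ is a sum of permutations of the tensors $\nabla^a\chi\otimes\partial_u\nabla^bU$ and $\partial_u\nabla^a\chi\otimes\nabla^bU$, with $a+b=j\ge1$. The preceding bounds show that each has norm at most $C\|U\|_*$.

(ii) Let $H(y,u)$ be one of the Gaussian vectors $\Phi(y)$, $\nabla\Phi(y)$ or $\partial_u\nabla^j\Phi(y)$ with $1\le j\le s$. The parameters range over $|y|\le4R$ and $|u|\le1$. We claim that
$$\mathbb E\|H\|_F^2\le L^2,\qquad\operatorname{Var}\langle S,H\rangle\le L^2/d\quad\text{whenever }\|S\|_F=1,\tag{A.1}$$
with $L^2=CdR^4$, $L^2=CdR^2$ and $L^2=Cd^j\log d$, respectively.

The first two cases follow directly from (2.2). In the third case, with $g\sim\mathcal N(0,I_d)$, the spectral representation gives
$$\mathbb E\|H\|_F^2=M_{j+1}\mathbb E\big[\langle u,g\rangle^2|g|^{2j}\big],\qquad
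\operatorname{Var}\langle S,H\rangle=M_{j+1}\mathbb E\big[\langle u,g\rangle^2\langle S,g^{\otimes j}\rangle^2\big].$$
The first expectation is at most $Cd^j$. By Cauchy–Schwarz and Gaussian hypercontractivity, the second is at most $C\,\mathbb E\langle S,g^{\otimes j}\rangle^2$.

In Wick's formula for this last expectation, each pairing takes $l\le\lfloor j/2\rfloor$ traces in each of the two copies of $S$. A trace increases the Frobenius norm by a factor at most $\sqrt d$. The expectation is therefore at most $Cd^{\lfloor j/2\rfloor}\le Cd^{j-1}$, which proves (A.1).

Gaussian concentration now gives $\mathbb P(\|H\|_F>L(1+r))\le e^{-dr^2/2}$. Take a net of the parameter set with mesh $d^{-C'}$. It has $e^{O(d\log d)}$ points. With probability at least $1-e^{-5d}$, we have $\|H\|_F\le CL\sqrt{\log d}$ on the whole net.

By (2.2), including the bound on $M_{s+2}$, every coordinate of $H$ is $d^C$-Lipschitz as a map from the parameter set to $L^2$. Choose $C'$ large in terms of $s$. Dudley's entropy bound and the Borell–TIS inequality then show that, with probability at least $1-e^{-5d}$, all of the at most $d^s$ coordinates vary by at most $d^{-s}$ between parameters at distance $d^{-C'}$.

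A union bound over the $s+2$ choices of $H$ shows that, with probability at least $1-e^{-4d}$, uniformly for $|y|\le4R$ and $|u|\le1$,
$$|\Phi|\le CR^2\sqrt d\log d,\qquad|\nabla\Phi|\le CR\sqrt d\log d,\qquad\|\partial_u\nabla^j\Phi\|_F\le Cd^{j/2}\log d.$$
Recall that $F=\lambda\Phi(\cdot/w)$ and $R=\sqrt d/w\ge1$. The three quantities defining $\|F\|_*$ are thus bounded by $C\lambda w^{-1}\log d$ times $R$, $R$ and $R^s$, respectively. This proves (ii). ∎
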